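\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\sB}{\mathsf B}
\newcommand{\sN}{\mathsf N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}

\begin{document}
\title{Kobayashi's conjecture for almost all hypersurfaces, and sharp versions
of the theorems of Montel and Lappan in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X\subset P^n(\C)$ be a union of hypersurfaces of prescribed degrees, of
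total degree $d$, whose equations lie outside a closed set of measure zero. We
prove that if $d\geq 2n+1$, the holomorphic mappings omitting $X$ form a normal
family, and that if $d\geq 2n+3$, a holomorphic curve $f$ in the unit disc is
normal as soon as $(1-|z|^2)f^{\#}(z)$ is bounded on $f^{-1}(X)$. Both bounds
are sharp for every $n$. For $n=1$ these are the three-point theorem of Montel
and the five-point theorem of Lappan. We also prove that for every $n\geq3$,
almost every hypersurface of degree $d\geq 2n-1$ is hyperbolic. Thus both of
Kobayashi's conjectures hold for almost all hypersurfaces, in the conjectured
degrees and in all dimensions.
\end{abstract}

\section{Introduction}
Two classical criteria show that a meromorphic function is controlled by its
behaviour over finitely many values. Below, $\triangle$ is the unit disc and
$f^{\#}$ is the spherical derivative.\\

\noindent{\bf Theorem A} (Montel). {\it The meromorphic functions in a plane
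domain which omit three given values form a normal family.}\\

\noindent{\bf Theorem B} (Lappan \cite{La}). {\it A meromorphic function $f$ in
$\triangle$ is normal if $(1-|z|^2)f^{\#}(z)$ is bounded on the preimage of five
given values.}\\

In $P^n(\C)$ the finite set becomes a hypersurface $X$, possibly reducible, and
one asks how small its degree may be. Tran Van Tan \cite{T} extended Theorem B
as follows.\\

\noindent{\bf Theorem C.} {\it Let $X$ be a union of $n(2n+1)+2$ hyperplanes in
general position. A holomorphic mapping $f:\triangle\to P^n(\C)$ is normal if
$(1-|z|^2)f^{\#}(z)$ is bounded on $f^{-1}(X)$.}\\

Son and Tan \cite{ST} treated hypersurfaces of degree $d$ in general position,
and needed $3n\binom{n+d}{n}-n+1$ of them. An example in \cite{T} shows that an
entire curve can be totally ramified over arbitrarily many hyperplanes in
general position, so the usual proof of Theorem B does not extend.

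Theorem A is classical for $2n+1$ hyperplanes in general position. For
irreducible $X$ it leads to the conjectures of Kobayashi \cite{Ko}. With the
bounds suggested by Zaidenberg \cite{Z}, they say that a general hypersurface of
degree $d\geq 2n+1$ has hyperbolic complement, and that for $n\geq 3$ a general
hypersurface of degree $d\geq 2n-1$ is hyperbolic. Jet differentials give these
conclusions in much larger degrees \cite{Siu,Bro,BD,BK}. Recently Guo, Hou and
Xie \cite{GHX} reached the sharp degrees in high dimensions.\\

\noindent{\bf Theorem D.} {\it Let $n\geq 9\cdot10^{13}$. Almost every
hypersurface of degree $d\geq2n-2$ in $P^n(\C)$ is hyperbolic, and almost every
hypersurface of degree $d\geq 2n+1$ has hyperbolic complement.}\\

Companion papers announced in \cite[\S1.7]{GHX} cover $n\geq13$ in the first
statement and $n\leq2$ or $n\geq7$ in the second, and extend the method to
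orbifolds. The same paragraph records as open the complements of degree $2n+1$
for $3\leq n\leq6$, and compact cases with $3\leq n\leq12$.

In section 5 we prove the following, with no restriction on $n$ other than the
one stated. Here $X=X_1\cup\dots\cup X_q$ has prescribed degrees $d_1,\dots,d_q$,
$d=\sum d_i$, and the equations lie outside a closed set of measure zero.
\begin{itemize}
\item If $q=1$, $n\geq3$ and $d\geq 2n-1$, then $X$ is hyperbolic.
\item Theorem A holds if $d\geq 2n+1$. More generally, it holds for mappings
with multiplicities at least $m_i$ over $X_i$ if $\sum d_i(1-1/m_i)>2n$.
\item Theorem B holds if $d\geq 2n+3$. So $2n+3$ hyperplanes suffice, and so
does one hypersurface of degree $2n+3$.
\end{itemize}
The bounds $2n+1$ and $2n+3$ are sharp for all $n$ and all ways of splitting the
degree. We do not prove that the exceptional set lies in a proper algebraic
subset, and we do not treat the compact case $d=2n-2$.

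These results follow from a Picard-type theorem, proved in section 4. The
determinant argument of Clemens, Ein and Voisin \cite{Cl,E,V}, in the logarithmic
form of \cite{Ch,PR}, shows that a large piece of a forbidden curve, of area $H$,
cannot follow all variations of the equations unless its own variation has size
$e^{cH}$. For $d=2n-1$ we add a version of the scroll argument of Coskun and
Riedl \cite{CR}. The idea of turning such an obstruction into a bound for the
measure of the exceptional set is due to Guo, Hou and Xie. From them we also take
the use of approximate solutions and of the coarea formula, and the device of
excluding common zeros by a B\'ezout identity.

The main difficulty is that B\'ezout's theorem allows $e^{CH}$ different pieces,
and $C$ may exceed $c$. In \cite{GHX} this is paid for by discarding directions
in the space of equations. The Sard-type theorem of section 3 removes the
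competition between $c$ and $C$. It applies the obstruction simultaneously on
nested discs of many sizes. Each size gives a definite gain, while the cost of
B\'ezout's theorem is paid only once.

\section{Notations}
We write $D(z,R)$ for an open disc, $D(R)=D(0,R)$, and $tB$ for the concentric
dilate of a disc or square $B$. Norms are Hermitian. For a holomorphic curve $f$
in $P^n(\C)$ with reduced representation $F=(F_0,\dots,F_n)$, put
\[
f^{\#}=\frac{|F\wedge F'|}{|F|^2},\qquad \mu_f=\frac1{2\pi}\Delta\log|F|,\qquad
T_f(z,R)=\int_0^R\mu_f(D(z,t))\frac{dt}t .
\]
By Jensen's formula, $T_f(z,R)$ is the mean of $\log|F|$ on $\partial D(z,R)$
minus its value at $z$. A curve $f$ in $\triangle$ is normal if its compositions
with the automorphisms of $\triangle$ form a normal family.\\

\noindent{\bf The Brody--Zalcman lemma} (\cite{Br,AK}). If a family of
holomorphic mappings of a domain $\Omega\subset\C^m$ into $P^n(\C)$ is not
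normal, there are members $f_k$, points $z_k\to z_0\in\Omega$ and vectors
$u_k\to0$ such that $f_k(z_k+\zeta u_k)$ converges locally uniformly on $\C$ to a
nonconstant entire curve $g$. If $m=1$, one can arrange that
$g^{\#}\leq g^{\#}(0)=1$.\\

\noindent{\bf Skoda's division theorem} (\cite{Sk}, in one variable). Let $h$ and
$F=(F_0,\dots,F_n)$ be holomorphic in a disc, with $\int|h|^2|F|^{-6}<\infty$.
Then $h=\sum F_lC_l$, where $C=(C_l)$ is holomorphic and
$\int|C|^2|F|^{-4}\leq2\int|h|^2|F|^{-6}$.

\begin{lemma}\label{atom}
Let $\nu\neq0$ be a positive measure on $\C$ with compact support and bounded
density, and let $c>0$ be small. As $H\to\infty$, every translate of the lattice
$cH^{-1/2}\mathbb Z[i]$ contains a set $Z$ of $\lfloor H\nu(\C)\rfloor$ points,
within $o(1)$ of the support of $\nu$, such that locally uniformly
\[
\sum_{\zeta\in Z}\log|z-\zeta|=H\int\log|z-\zeta|\,d\nu(\zeta)+\log\dist(z,Z)+o(H).
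\]
\end{lemma}
\begin{proof}
If $c^{-2}$ exceeds the density, we can choose $Z$ so that its counting measure,
divided by $H$, tends weakly to $\nu$. Apart from the nearest one, the points
within $\delta$ of $z$ contribute $O(H\delta^2\log(1/\delta))$. Weak convergence
applies to the others. Now let $\delta\to0$.
\end{proof}

\section{A Sard-type theorem on nested discs}
Fix integers $r,d_0\geq1$, numbers $0<\gamma<1/4$ and $\mathfrak n\geq1$, a finite
dimensional Hermitian space $\cP$, a compact set $\cK\subset\cP$, and a compact
neighbourhood $\cK'$ of $\cK$. Let $L$ be large in terms of $r$ and $\gamma$, and
put $\theta=e^{-L}/2$. Let $j_0$ be any integer which is large enough in terms of
$L,r,d_0,\gamma,\dim\cP$.

A {\it tower} consists of a number $\rho>0$ and finite families $\cB_j$
$(j_0<j\leq J)$, each made of disjoint discs, with the following two properties.
The numbers $S_j=\rho\,(j!/j_0!)^{40}$ are at most $1/4$. If $B'\in\cB_i$ meets
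$B\in\cB_j$ and $i<j$, then
\begin{equation}\label{nest}
B'\subset(1-j^{-2})B,\qquad \operatorname{rad}B'\leq j^{-10}\operatorname{rad}B .
\end{equation}
The {\it size} of the tower is $\sum_j S_j\,\#\cB_j/(j\log j)$.

Fix a nondecreasing $C^2$ function $\phi$ which equals $0$ for $t\leq0$, $t^4$ on
$[0,1/2]$, and $1$ for $t\geq1$. For $B=D(o,R)\in\cB_j$, let $\chi_B$ be a
standard cut-off function, equal to $1$ on $(1-j^{-2})B$ and supported in
$(1-j^{-2}/2)B$. Put
\[
\sigma_B(z)=\phi\Big(\frac1L\log\frac R{|z-o|}\Big),\qquad S_j'=j^{-8}S_j,\qquad
\tau_B=S_j\sigma_B+S_j'\chi_B .
\]
With an absolute constant $C$,
\begin{equation}\label{log}
\int_B\big(|\Delta\sigma_B|+|\nabla\sigma_B|^2/\sigma_B\big)\leq C/L .
\end{equation}

From now on $H\to\infty$. The symbols $O,o$ and the constants $c>0$ may depend on
the tower, while $C_L$ depends only on $L$. A {\it system} consists of the
following data.

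(1) Sets $Z_1,\dots,Z_r$ in a fixed disc, with $\sum\#Z_k\leq\mathfrak nH$. Given
these, we apply Lemma \ref{atom} to the positive and negative parts of
$\Delta\tau_B/2\pi$. We obtain rational functions $\varrho_B$ with
$\varrho_B(\infty)=1$, having at most $H\int|\Delta\tau_B|$ poles $\nu$, all
simple and outside $\theta B$, such that
\[
|\varrho_B(z)|=e^{-H\tau_B(z)+o(H)},\qquad
|\res_\nu\varrho_B|=e^{-H\tau_B(\nu)+o(H)} .
\]
In the first formula the upper bound holds at distance $\geq e^{-\sqrt H}$ from
the poles, and the lower bound at that distance from the zeros. We translate the
lattices so that all these zeros and poles are at distance $\geq H^{-2}$ from one
another and from the $Z_k$. The poles and the points of the $Z_k$ are called
{\it nodes}.

(2) For each $B$, a circle $\Gamma_B\subset\theta B$ and a point
$z_B\in\theta B$, both at distance $\geq H^{-2}$ from all nodes.

(3) For each $B$, a polynomial $h_B$ on $\cP\times\C^{2r}$, and polynomial
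mappings $P_z$ of $\cP\times\C^r$ into a fixed Hermitian space, continuous in
$z\in\Gamma_B$. Their degrees are less than $d_0$ and their coefficients are at
most $e^{\rho H}$.

A {\it field} is a rational mapping $\psi=(\psi_1,\dots,\psi_r)$ with simple poles
and $\psi(\infty)=0$. We write $\|\psi\|$ for the largest modulus of its residues.
It is {\it plain} if the poles of each $\psi_k$ lie in $Z_k$, and it is a
{\it $B$-field} if the poles of $\varrho_B$ are allowed as well. For $b\in\cP$ and
$t\in\C$, put
\[
\cE_B(b,\psi,t)=\Big(\big(P_z(b,\psi(z))\big)_{z\in\Gamma_B},\;
t\,h_B(b,\psi(z_B),\psi'(z_B))-1\Big)\in L^2(\Gamma_B)\oplus\C .
\]
The system is {\it solvable at $b$} if there are a plain field $\psi$ and numbers
$t_B$ such that $\|\psi\|,|t_B|\leq e^{\rho H}$ and
$|\cE_B(b,\psi,t_B)|\leq e^{-H}$ for all $B$.

The system is {\it rigid} if for no $j$ and no $B\in\cB_j$ do there exist
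$b\in\cK'$, a $B$-field $\psi$, a number $t$, and $B$-fields $\dot\psi$ and
numbers $\dot t$ depending linearly on $\dot b\in\cP$, such that for
$|\dot b|\leq1$
\begin{equation}\label{rigid}
\|\psi\|,\ |t|,\ \|\dot\psi\|\leq e^{\gamma S_jH},\qquad
|\cE_B(b,\psi,t)|,\ |d\cE_B(\dot b,\dot\psi,\dot t)|\leq e^{-S_jH/2}.
\end{equation}

\begin{theorem}\label{Sard}
Fix a tower of size at least $10^4\mathfrak n/\gamma$. There is $c>0$ such that,
for all large $H$ and every rigid system, the set of $b\in\cK$ at which the system
is solvable has Lebesgue measure at most $e^{-cH}$.
\end{theorem}

We count approximate solutions by a Gaussian volume. Let $w=(w_i)$ be a finite
family of polynomial mappings of $\C^N$ into Hilbert spaces, which includes a
system of affine coordinates of $\C^N$. For positive weights $a=(a_i)$, put
\[
\cG(w,a)=\pi^{-N}\int_{\C^N}e^{-|w|^2}\det(dw^*a\,dw),\qquad
dw^*a\,dw=\sum_i a_i\,dw_i^*dw_i .
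\]
This is invariant under affine changes of variables, increasing in $a$, and
multiplicative for families in separate variables. A variable which occurs only as
a multiple of itself, with weight $a_i$, contributes the factor $a_i$. Part (i) of
the next lemma is a Gaussian form of the monotonicity of generalized Lelong
numbers \cite{De}.

\begin{lemma}\label{Gauss}
{\rm(i)} If $v_i>0$ and $a_iv_i$ is independent of $i$, then
$\cG((e^{v_i}w_i),a)\leq\cG(w,a)$.

{\rm(ii)} For every point $p$ we have $\cG(w,1)\geq2^{-N}e^{-2|w(p)|^2}$.

{\rm(iii)} Let $w=(x,y)$, where $x$ has $N'\leq N$ scalar components. For
$\Lambda\geq1$ and $Q=\Lambda^{\Lambda/2}$,
\[
\cG\big(\sqrt8\,(x,Qy),(\Lambda^2,1)\big)\leq256^N\,\cG\big((x,y),(\Lambda,1)\big)^2 .
\]
\end{lemma}
\begin{proof}
(i) Let $a_iv_i=k$ and $\varphi=\sum e^{2tv_i}|w_i|^2$. Give $\C^N$ the K\"ahler
metric $\sum a_ie^{2tv_i}|dw_i|^2$. Its derivative in $t$ is
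$2k\,\partial\bar\partial\varphi$. Integration by parts gives
\[
\frac d{dt}\int e^{-\varphi}dV
=\int e^{-\varphi}(2k\tr\partial\bar\partial\varphi-\dot\varphi)\,dV
=\int e^{-\varphi}(2k|\partial\varphi|^2-\dot\varphi)\,dV .
\]
By the Cauchy--Schwarz inequality,
$|\partial\varphi|^2\leq\sum e^{2tv_i}|w_i|^2/a_i=\dot\varphi/2k$.

(ii) By (i) and Fatou's lemma,
\[
\cG(\sqrt2(w-w(p)),1)\geq\liminf_{t\to\infty}\cG(t(w-w(p)),1)\geq1 .
\]
Now use $|w|^2\leq2|w-w(p)|^2+2|w(p)|^2$.

(iii) Put $\cM=\cG((x,y),(\Lambda,1))$. For $x_0\in\C^{N'}$ let $\delta(x_0)$ be the
minimum on $\C^N$ of $\Lambda|x-x_0|^2+|x|^2+|y|^2$, and let
$d\nu=(\Lambda/\pi)^{N'}dx_0$. Apply (ii) to $(\sqrt\Lambda(x-x_0),x,y)$ and
integrate in $x_0$. This gives
\[
\int e^{-2\delta}d\nu\leq2^N\cG((x,y),(\Lambda+1,1))\leq4^N\cM .
\]
Let $dV$ be $\pi^{-N}$ times the volume form of $\Lambda^2|dx|^2+Q^2|dy|^2$. Apply
(i) to $\sqrt2(x-x_0,y)$, with weights $(\Lambda,1)$ and factors
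$(\sqrt\Lambda,Q)$. Since $2|x-x_0|^2\geq|x|^2-2|x_0|^2$ and
$|x_0|^2\leq2\delta(x_0)$, we get
\[
\int e^{-2\Lambda|x-x_0|^2-2Q^2|y|^2}dV\leq e^{4\delta(x_0)}\cM .
\]
Hence $\int e^{-8(\Lambda|x-x_0|^2+|x|^2+Q^2|y|^2)}dV\leq e^{-2\delta(x_0)}\cM$.
Integrate against $\nu$. The left side becomes $8^{-N-N'}$ times the volume to be
estimated, and the right side is at most $4^N\cM^2$.
\end{proof}

We shall use two further remarks. First, suppose that $N=O(H)$, that the degrees,
the weights and their inverses are $O(1)$, that the coefficients are $e^{O(H)}$,
and that $|w(x)|\geq c|x|$ and $|dw(\dot x)|\geq c|\dot x|$. Then
$\cG(w,a)\leq e^{O(H^2)}$, and the region $|w|>H^2$ contributes $O(e^{-cH^4})$. We
call additive errors of this size {\it negligible}. Two such families are
{\it close} if $|w-w'|+\|dw-dw'\|\leq e^{-cH}$ for $|x|\leq H^3$. Comparing the
integrands, we then have $\cG(w',a)\leq2\cG(w,a)$ up to a negligible error.

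Second, if the variables are $(b,x)$, then
\begin{equation}\label{Schur}
\det(dw^*a\,dw)=\det(d_xw^*a\,d_xw)\det\mathsf S,\qquad
\mathsf S(\dot b)=\min_{\dot x}\sum a_i|dw_i(\dot b,\dot x)|^2 .
\end{equation}
Here $\mathsf S$ is a Hermitian form, and the minimizing $\dot x$ is linear in
$\dot b$.

The next lemma treats systems with few unknowns. It is the one-scale argument of
\cite{GHX} in our language, and will be used in section 4.

\begin{lemma}\label{few}
Given $C_1,d_0,\eps>0$ there is $\delta>0$ such that the following holds for large
$H$. Let $P$ be a polynomial mapping of $\cP\times\C^N$ into a Hilbert space, with
$N\leq\delta H$, degree at most $d_0$, and coefficients at most $e^{C_1H}$. Suppose
that at no point with $b\in\cK$ and $|x|,|P|\leq e^{\eps H}$ is there a linear map
$\dot b\mapsto\dot x$ with $|\dot x|,|dP(\dot b,\dot x)|\leq e^{\eps H}|\dot b|$.
Then the set of $b\in\cK$ for which some $x$ satisfies $|x|,|P(b,x)|\leq1$ has
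measure at most $e^{-\eps H}$.
\end{lemma}
\begin{proof}
Put $\Lambda=C_1+d_0+1$. In the variables $e^{-H}(b,x)$, the family
$(e^{-H}b,e^{-H}x,e^{-\Lambda H}P)$ is close to the one with $P=0$. Lemma
\ref{Gauss}(i), with weights $(\Lambda,\Lambda,1)$, gives
$\cG((b,x,P),1)=O(\Lambda^N)$. Where $b\in\cK$ and $|(x,P)|\leq H^2$, the form
$\mathsf S$ is at least the identity and has an eigenvalue at least $e^{2\eps H}$.
So
\[
\int_{\cK}\cG((x,P(b,\cdot)),1)\,db=O(\Lambda^Ne^{-2\eps H}).
\]
By Lemma \ref{Gauss}(ii), the integrand is at least $2^{-N}e^{-4}$ on the set in
question.
\end{proof}

\noindent{\bf Proof of Theorem \ref{Sard}.}
Let $\ell_j$ be the power of $2$ in $[100j\log j,\,200j\log j)$. Then
$\ell_j/\ell_{j-1}$ is $1$ or $2$.

{\it Step 1. A sequence of Gaussian volumes.}
The {\it slow} unknowns are the residues of a plain field $\psi^0$ and the numbers
$t_B$. The {\it fast} unknowns of a disc $B$ are the residues of a field $\psi^B$
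whose poles are those of $\varrho_B$.

At stage $j$, the discs of the families $\cB_i$ with $i\leq j$ are {\it present}.
Let $B$ be present, let $\widehat B$ be the largest present disc containing it, and
let $\psi^0_{\widehat B}$ be the part of $\psi^0$ with poles in $\widehat B$. The
{\it block} of $B$ is
\[
\cE_B\Big(b,\ \psi^0_{\widehat B}+\sum_{B\subset B'\subset\widehat B}\psi^{B'},\ t_B\Big),
\]
where the inclusions need not be strict. The family $w$ consists of all slow
unknowns, and of the fast unknowns and blocks of the present discs. Each member is
multiplied by a positive constant independent of $H$, and by $e^{sH}$, where $s$ is
called its {\it exponent}. We use the unknowns so multiplied as variables. The
weight $a$ is $e^{\ell_j}$ on slow unknowns and $1$ on the other members.

Put $\cM(b)=\cG(w,a)$. The unknowns and blocks attached to different maximal
present discs are separate. So $\cM(b)$ is a product of one factor for each maximal
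present disc, and a factor $e^{\ell_j}$ for each remaining slow unknown.

At stage $j_0$ there are only slow unknowns, with exponent $-3\rho$. To pass from
stage $j-1$ to stage $j$, we first rescale as in Lemma \ref{Gauss}(iii) if
$\ell_j=2\ell_{j-1}$, taking for $x$ the slow unknowns. This changes no exponent.
Then we perform two operations for each $B\in\cB_j$. The maximal discs strictly
inside $B$ are called its {\it children}.

{\it Insertion.} Make $B$ present. Give its block the exponent $-(4d_0+6)\rho$. Put
$\beta_B=-(3+2^{-j})\rho$, and give the fast unknowns at the pole $\nu$ the exponent
$\beta_B+S_j'\chi_B(\nu)$.

{\it Tightening.} A residue is located at its pole, $t_{B'}$ at $z_{B'}$, and the
value of $P_z$ at $z$. Put $\varsigma=2^{-j-2}\rho/S_j$. To each member of the factor
of $B$ assign the value $\tilde\sigma$ of $\sigma_B+\varsigma$ at its location. There
is one exception: for the fast unknowns and blocks of a child and of the discs inside
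it, use the centre of that child. Raise the exponent of each member by
$S_j\tilde\sigma/a$. Raise $\beta_B$ by $S_j\varsigma$, and for $B'\subsetneq B$
raise $\beta_{B'}$ by the same amount as the fast unknowns of $B'$.

Since $\sum2S_je^{-\ell_j}\leq\rho$, the slow exponents stay in $[-3\rho,-2\rho]$.
All exponents stay below $1/2$. For every present disc $B$ we always have
$\beta_B\geq-4\rho$ and
\begin{equation}\label{inv}
\beta_B\leq s_{B,\nu}\leq\beta_B+\tau_B(\nu),\qquad
s_{B''}\leq\beta_B+\tau_B(z)-(4d_0+2)\rho\quad(B''\subset B,\ z\in\theta B''),
\end{equation}
where $s_{B,\nu}$ is a fast exponent and $s_{B''}$ is the exponent of a block.
Indeed, before $B$ is inserted the blocks inside it have been raised by at most
$2\sum_{i<j}S_i\leq S_j'/2$. The oscillation of $S_j\sigma_B$ on a child is at most
$C_Lj^{-10}S_j\leq S_j'/2$. At later stages all exponents in (\ref{inv}) are raised
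by the same amount as $\beta_B$.

When the variables are at most $H^3$ and $b\in\cK'$, the fields and their
derivatives are at most $e^{4\rho H+o(H)}$ on all $\Gamma_B$ and at all $z_B$. The
gradients of the polynomials defining the blocks are then at most
$e^{(4d_0-3)\rho H+o(H)}$.

For $\varrho=\varrho_{B'}$, with poles $\nu$, we shall use the partial fraction
identities
\begin{equation}\label{split}
\frac1{z-\zeta}=\frac{\varrho(z)}{\varrho(\zeta)(z-\zeta)}
-\sum_\nu\frac{\res_\nu\varrho}{\varrho(\zeta)(\nu-\zeta)}\,\frac1{z-\nu},
\qquad 1=\varrho(z)-\sum_\nu\frac{\res_\nu\varrho}{z-\nu}.
\end{equation}
Let $\zeta$ be at distance $\geq e^{-\sqrt H}$ from $z$ and from the zeros and poles
of $\varrho$, and let $z$ be at least that far from the poles. In the first identity,
the first term on the right is at most
$e^{H(\tau_{B'}(\zeta)-\tau_{B'}(z))+o(H)}$, and the coefficient of $1/(z-\nu)$ is at
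most $e^{H(\tau_{B'}(\zeta)-\tau_{B'}(\nu))+o(H)}$. The same bounds hold in the second
identity with $0$ in place of $\tau_{B'}(\zeta)$.

{\it Step 2. Insertion costs a bounded factor.}
Fix $B\in\cB_j$. Let $\cM^-(b)$ be the product of the factors of $\cM(b)$ that merge
when $B$ is inserted, and let $\cM^+(b)$ be the factor of $B$ after tightening. Let
$N_B$ be the number of its unknowns.

Fix $b_0\in\cK$. In Steps 2--4, $w$ denotes the part of the family attached to $B$,
in which $b-b_0$ is regarded as one more slow unknown. It is located at the centre of
$B$ and has initial exponent $S_j'$. We claim that just after insertion, up to a
negligible error,
\begin{equation}\label{insert}
\cG(w,a)\leq O(1)\,\cM^-(b_0).
\end{equation}

Let $B'$ be a child. Insertion adds terms $x/(z-\zeta)$ to the fields in all blocks
inside $B'$. Here $x$ is a slow unknown with $\zeta\in B\setminus B'$, or a fast
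unknown of $B$. In both cases its exponent is at least
$-(3+2^{-j})\rho+\tau_{B'}(\zeta)$. On the other hand
$\beta_{B'}\leq-(3+\frac32 2^{-j})\rho$, because $B'$ has been maximal until now.

Split each new term by (\ref{split}) and absorb the sum over $\nu$ into $\psi^{B'}$.
By the first part of (\ref{inv}), this is a linear change of variables within
$e^{-cH}$ of the identity. The remainder is at most
$e^{H(4\rho-\tau_{B'})+o(H)}$ on the circles and marked points inside $B'$, and by
Cauchy's estimate so is its derivative. By the second part of (\ref{inv}), it changes
the blocks and their differentials by at most $e^{-cH}$. The new block of $B$ and its
differential are at most $e^{-cH}$. So is the effect of replacing $b$ by $b_0$ in the
old blocks, whose exponents are at most $S_j'-(4d_0+6)\rho$.

Thus, after the change of variables, $w$ is close to the old family at $b_0$ together
with free variables. The free fast variables have weight $1$, and (\ref{insert})
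follows. The same comparison gives $\cM^-(b_0)\leq2\cM^-(b)$ for
$|b-b_0|\leq e^{-2S_j'H}$, up to a negligible error.

{\it Step 3. Tightening costs little.}
Put $\tilde g=-\log\tilde\sigma$. By Lemma \ref{Gauss}(i), tightening does not
increase $\cG(w,ae^{\tilde g})$. We must compare the weights $ae^{\tilde g}$ and $a$.
Let $\Sigma_0$ be the sum of $\tilde g$ over the unknowns. We claim that both before
and after tightening, at every point where $|w|\leq H^2$,
\begin{equation}\label{flux}
\Big|\log\frac{\det(dw^*ae^{\tilde g}dw)}{\det(dw^*a\,dw)}-\Sigma_0\Big|
\leq\frac{\gamma S_jH}{16}+\frac{N_B}{2j^6}.
\end{equation}

The logarithm equals $\int_0^1\tr(\tilde g\Pi_\lambda)\,d\lambda$, where
$\Pi_\lambda$ is the orthogonal projection onto the range of
$(ae^{\lambda\tilde g})^{1/2}dw$. Fix $\lambda$ and consider
$\tr(\tilde g\Pi_\lambda)-\Sigma_0$. Delete the rows and columns of $b$ and of the
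$t_{B'}$, and the last row of each block. This changes the projection by an operator
of bounded rank, and hence changes our quantity by $O(1)$. Next replace $\tilde g$ by
the value of
\[
g=-\log(\sigma_B+\varsigma)
\]
at the location. By (\ref{nest}), this changes it by at most $C_Lj^{-8}N_B$.

The range is now the graph of an operator $\sB$ from the residues to the blocks. Call
the fast unknowns of a disc $B'\subset B$ its {\it group}, and put the slow residues
in the group of $B$. Consider the column of a residue at $\nu$, in the $k$-th
component and in the group of $B'$. It vanishes on the blocks of discs not contained
in $B'$, and on the others it equals
\[
\mathsf J_k(z)\,\frac{\mathsf d_\nu}{z-\nu},\qquad\text{where}\quad
|\mathsf J_k(z)|\leq e^{H(\beta_{B'}+\tau_{B'}(z))},\quad
\mathsf d_\nu\leq O(1)e^{-H\beta_{B'}} .
\]
Here $\mathsf J_k$ is the weighted derivative of the block with respect to the value
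of the $k$-th component of its field. The number $\mathsf d_\nu$ is comparable to
$e^{-sH}$, where $s$ is the exponent of the residue. The bounds follow from
(\ref{inv}); for the slow residues we use $\beta_B\leq-3\rho$.

For a real function $v$ of the location, put
\[
\sB_v=e^{v/2}\sB e^{-v/2},\qquad\Phi(v)=\log\det(1+\sB_v^*\sB_v).
\]
By the Cauchy--Binet formula, $\Phi$ is convex. Its differential at $0$ is a signed
measure $\varpi$, of total mass $0$ and variation at most $2N_B$. The quantity to be
estimated is $\varpi(g)$.

Take $v=\pm2\log|z-\zeta|$, where $\zeta\in B$ is at distance $\geq e^{-\sqrt H}$ from
the nodes, the circles, and the zeros of all $\varrho_{B'}$. We have
\[
\frac{\nu-\zeta}{z-\zeta}\,\frac1{z-\nu}=\frac1{z-\nu}-\frac1{z-\zeta},\qquad
\frac{z-\zeta}{\nu-\zeta}\,\frac1{z-\nu}=\frac1{z-\nu}+\frac1{\nu-\zeta}.
\]
So, up to unitary factors, $\sB_v$ is $\sB$ plus one operator $\mathsf u\mathsf v$ of
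rank one for each pair $(B',k)$. The row $\math sf v$ has norm at most
$e^{-H\beta_{B'}+o(H)}$. The column $\mathsf u$ is $\mathsf J_k/(z-\zeta)$ or
$\mathsf J_k$, restricted to the blocks inside $B'$. By (\ref{split}) and
(\ref{inv}),
\[
\mathsf u=\mathsf u'+\sB\xi,\qquad
|\mathsf u'|,\ |\xi|\leq e^{H(\beta_{B'}+\tau_{B'}(\zeta))+o(H)},
\]
with $\xi$ supported on the fast unknowns of $B'$. Therefore
\[
\Big[1,\ \sB+\sum\mathsf u\mathsf v\Big]=[1,\ \sB]\Big(1+\sum K_{B',k}\Big),\qquad
K_{B',k}=\binom{\mathsf u'}{\xi}(0,\ \mathsf v).
\]
Each $K_{B',k}$ has rank one and norm at most $e^{H\tau_{B'}(\zeta)+o(H)}$. Every
exterior power of $1+\sum K_{B',k}$ has norm at most $\prod(1+\|K_{B',k}\|)$, since
each summand occurs at most once in its expansion. Restrict the target to a finite
dimensional space containing all the columns involved, and use
$\det(1+\sB^*\sB)=\det([1,\sB][1,\sB]^*)$. We obtain
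\[
\Phi(v)-\Phi(0)\leq2rH\sum_{B'\subset B}\tau_{B'}(\zeta)+o(H).
\]
By convexity $\varpi(v)\leq\Phi(v)-\Phi(0)$. Using both signs, we find
\[
|\varpi(\log|\cdot-\zeta|)|\leq rH\big(S_j\sigma_B+2S_j'\chi_B\big)(\zeta)+o(H).
\]
Now $g$ is a constant plus the logarithmic potential of $\Delta g/2\pi$. The excluded
points $\zeta$ have area $O(e^{-\sqrt H})$ and contribute $o(1)$. By (\ref{log}) we
have $\int\sigma_B|\Delta g|\leq C/L$, and also $\int\chi_B|\Delta g|\leq C_Lj^4$.
Hence
\[
|\varpi(g)|\leq rHS_j(C/L+C_Lj^{-4})+o(H).
\]
By the choice of $L$ and $j_0$, this proves (\ref{flux}). Applying it twice and using
(\ref{insert}), we see that after tightening, up to a negligible error,
\begin{equation}\label{total}
\cG(w,a)\leq O(1)\exp\big(\gamma S_jH/8+j^{-6}N_B\big)\,\cM^-(b_0).
\end{equation}

{\it Step 4. Rigidity gives a gain.}
After tightening, the block of $B$ has exponent at least $S_j-(4d_0+6)\rho$, and every
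unknown has exponent at least $-4\rho$. Apply (\ref{Schur}), with $b$ itself as a
variable, at a point where $|w|\leq H^2$. The form $\mathsf S$ is at least the
identity. It has an eigenvalue at least $e^{\gamma S_jH}$, for otherwise the
minimizing lift would satisfy (\ref{rigid}). The exponent of $b-b_0$ is less than
$2S_j'$. So, up to a negligible error,
\[
\int_{|b-b_0|\leq e^{-2S_j'H}}\cM^+(b)\,db\leq O(1)\,e^{-\gamma S_jH}\cG(w,a).
\]
Cover $\cK$ by disjoint cubes of diameter $e^{-2S_j'H}$, and choose $b_0\in\cK$ in each
cube. We have $4S_j'\dim\cP<\gamma S_j/8$. By (\ref{total}), Step 2 and Markov's
inequality, outside a set of $b\in\cK$ of measure $O(e^{-\gamma S_jH/4})$,
\begin{equation}\label{gain}
\cM^+(b)\leq\exp\big(-\gamma S_jH/2+j^{-6}N_B\big)\,\cM^-(b)+O(e^{-cH^4}).
\end{equation}

{\it Step 5. Conclusion.}
The number of discs is fixed. So (\ref{gain}) holds for all of them outside a set of
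measure $e^{-cH}$. Take $b$ outside this set, and suppose that the system is solvable
at $b$.

After stage $J$, replace $\psi^0_{\widehat B}$ by $\psi^0$ in all blocks. As in Step
2, this multiplies $\cM(b)$ by at most $2$. The given solution, with all fast unknowns
zero, is then a point where $|w|\leq1$. By Lemma \ref{Gauss}(ii), the final volume is
at least $2^{-N}e^{-2}$, where $N$ is the total number of unknowns. Going backwards, we
see that the volumes at all stages are at least $e^{-O(H)}$. So the negligible errors
can be dropped.

At stage $j$ put
\[
\Theta_j=\frac{\log\cM(b)+6N}{\ell_jH}.
\]
Then $\Theta_{j_0}\leq2\mathfrak n$ and $\Theta_J\geq-o(1)$. Doubling $\ell$ does not
increase this quantity, by Lemma \ref{Gauss}(iii), because $\log256<6$. By (\ref{log}),
a disc of $\cB_j$ brings at most $\gamma S_jH/24$ new unknowns.

Put $\Sigma=\sum S_j\#\cB_j/\ell_j$. By hypothesis $\Sigma\geq50\mathfrak n/\gamma$. At
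stage $j$ we have $N/(\ell_jH)\leq\mathfrak n+\Sigma$. So (\ref{gain}) gives
\[
\Theta_J\leq2\mathfrak n-\frac\gamma4\Sigma+(\mathfrak n+\Sigma)\sum_{j>j_0}j^{-6}+o(1)
\leq3\mathfrak n-\frac\gamma8\Sigma+o(1)<-1 .
\]
This contradiction proves the theorem.\hfill$\square$

\section{A Picard-type theorem for almost all hypersurfaces}
Fix $n$ and positive integers $d_1,\dots,d_q$, and put $d=\sum d_i$. Let $\cP$ be the
space of tuples $b=(Q_1,\dots,Q_q)$ of forms of these degrees in $x_0,\dots,x_n$. Put
$X_i=\{Q_i=0\}$ and $X=\bigcup X_i$. We consider three cases, each with its own notion
of an {\it admissible} curve $f$.
\begin{itemize}
\item[(C1)] Let $q=1$, $n\geq3$ and $d\geq2n-1$. The curve is admissible if it lies in
$X$.
\item[(C2)] Let $m_i\in\{1,2,\dots,\infty\}$ satisfy $\sum d_i(1-1/m_i)>2n$. The curve
is admissible if each $Q_i(F)$ either vanishes identically or has only zeros of
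multiplicity at least $m_i$ (no zeros if $m_i=\infty$).
\item[(C3)] Let $d\geq2n+3$. The curve is admissible if, for each $i$, either $Q_i(F)$
vanishes identically or $f^{\#}=0$ at all its zeros.
\end{itemize}

\begin{theorem}\label{Picard}
In each of the three cases, the set of $b\in\cP$ for which there is a nonconstant
admissible entire curve is closed and has measure zero.
\end{theorem}

Admissibility is preserved by affine changes of the variable. By Hurwitz's theorem it
is also preserved by locally uniform limits, even when $b$ varies. By the
Brody--Zalcman lemma we may therefore normalize our curves by
$f^{\#}\leq f^{\#}(0)=1$, and the set in the theorem is closed.

Let $\cP^\circ$ be the nonempty Zariski open set on which the $X_i$ are smooth and cross
normally, and on which, in case (C1), $X$ contains no line. Fix a compact set
$\cK\subset\cP^\circ$ with a compact neighbourhood $\cK'\subset\cP^\circ$. For
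$I\subset\{1,\dots,q\}$ put $X_I=\bigcap_{i\in I}X_i$. Let $E_I$ be the set of $b\in\cK$
such that $X_I$ contains a nonconstant admissible entire curve, but no $X_{I'}$ with
$I'\supsetneq I$ does. It suffices to prove that each $E_I$ has measure zero.

We fix $I$ with $n'=n-\#I\geq1$; in case (C1), $I=\{1\}$. Put
$d'=\sum_{i\notin I}d_i$. For an integer $M\geq2$, define a subharmonic function $V$ and
a number $\kappa$ by
\[
\begin{array}{lll}
\text{(C1)}&V=0,&\kappa=0;\\[2pt]
\text{(C2)}&V=\sum_{i\notin I}(\frac1{m_i}+\frac1M)\log|Q_i(F)|,&
\kappa=\sum_{i\notin I}(\frac1{m_i}+\frac1M)d_i;\\[4pt]
\text{(C3)}&V=\log|F\wedge F'|+\frac1M\sum_{i\notin I}\log|Q_i(F)|,\quad&\kappa=2+d'/M .
\end{array}
\]
Choose $M$ so that $d-\kappa>2n$ in cases (C2) and (C3). The index $\alpha$ will run
over the nonzero vectors $(\alpha_i)_{i\notin I}$ with entries in $\{0,\dots,M\}$, and
$e_i$ denotes a unit vector.

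Let $f$ be nonconstant and admissible near a closed disc, and contained in no $X_i$ with
$i\notin I$. At each point, write the vector of the multiplicities of these $Q_i(F)$ as
one vector with entries less than $M$ plus a sum of vectors $Me_i$. This gives finite
Blaschke products $A^0_\alpha$ and zero-free functions $G_i$ in the disc such that
\begin{equation}\label{fact}
Q_i(F)=G_i\prod_\alpha(A^0_\alpha)^{\alpha_i},\qquad
V-\sum_\alpha\log|A^0_\alpha|\ \text{ is subharmonic}.
\end{equation}
The second statement holds by admissibility, since $\prod A^0_\alpha$ has order at most
$1+\frac1M\sum\operatorname{ord}Q_i(F)$ at each of its zeros. If we absorb $G_i$ into
$A^0_{e_i}$, we obtain a solution of the system $\cR=0$, where
\[
\cR_i(F,A)=Q_i(F)-\prod_\alpha A_\alpha^{\alpha_i}\quad(i\notin I),\qquad
\cR_i(F,A)=Q_i(F)\quad(i\in I).
\]
We write $d\cR$ for the differential in $(F,A)$.

\begin{lemma}\label{obstruction}
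There is $\eps>0$ such that, for all large $T$ and all $b\in\cK'$, the following is
impossible. The functions $F$, $A_\alpha$ and $\omega_\alpha$ are holomorphic near
$\overline\triangle$, the $\omega_\alpha$ have no zeros, and the holomorphic vector
$U(\dot b)=(\dot F,\dot A)$ depends linearly on $\dot b\in\cP$. With
$\|(v,a)\|=|v|+\sum|a_\alpha/\omega_\alpha|$, and for $|\dot b|\leq1$:
\begin{itemize}
\item[\rm(a)] $\|(F,A)\|,\ \|(F',A')\|,\ \|U(\dot b)\|\leq e^{\eps T}$ on
$\overline\triangle$;
\item[\rm(b)] $|\cR|,\ |\cR'|,\ |\dot b(F)+d\cR(U(\dot b))|\leq e^{-T/\eps}$ on
$\overline\triangle$;
\item[\rm(c)] $|F|\geq e^{-4T}$ on $\overline\triangle$, and $|F|\geq e^{-\eps T}$ on
$\partial\triangle$;
\item[\rm(d)] at some point $z_0\in\triangle$ we have $|F|\leq e^{-(1-\eps)T}$ and
\[
|F\wedge F'|\geq e^{-(2+\eps)T},\quad\prod_{i\notin I}|Q_i(F)|\geq e^{-(d'+\eps)T},\quad
\prod_\alpha|A_\alpha/\omega_\alpha|\geq e^{-(\kappa+\eps)T}.
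\]
\end{itemize}
\end{lemma}
\begin{proof}
The constants $C,c$ below do not depend on $\eps$ or $T$. Call a quantity
{\it moderate} if it is at most $e^{C\eps T}$, and {\it small} if it is at most
$e^{CT-T/\eps}$. Call a holomorphic vector $W=(v,a)$ {\it tangent} if $\|W\|$ is moderate
and $d\cR(W)$ is small.

{\it Tangent vectors.}
For numbers $\lambda=(\lambda_i)_{i\notin I}$, let $\lambda A$ have the entry
$\lambda_iA_{e_i}$ in the place $e_i$, and zeros elsewhere. Put $\lambda_i=0$ for
$i\in I$. The vectors $W_0=(F,(d_i)A)$ and $W_1=(F',A')$ are tangent. So is
\[
W_{lm}(G)=F_l\,U(x_mG)-F_m\,U(x_lG)
\]
for every moderate tuple $G$ of forms of degrees $d_i-1$.

Let $F_0$ be the largest coordinate at $z_0$. Let $\xi$ be a unit vector annihilated by
the $dQ_i$, $i\in I$, at $F(z_0)$. Choose $\lambda$ so that the forms
$G_i=x_0\partial_\xi Q_i-\lambda_iQ_i$ vanish at $F(z_0)$. It is moderate by (d). The
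vector $Y=(F_0\xi,\lambda A)+U(G)$ is tangent. Write
\[
G=\sum_{m\geq1}\Big(x_m-\frac{F_m(z_0)}{F_0(z_0)}x_0\Big)G^m
\]
with moderate $G^m$. Then
\begin{equation}\label{W}
W=F_0Y-\sum_mW_{0m}(G^m)
\end{equation}
is tangent, and its first component at $z_0$ is $F_0(z_0)^2\xi$. Choose $n'-1$
orthonormal such $\xi$, orthogonal to $F(z_0)$ and $F'(z_0)$. This gives tangent vectors
$W_2,\dots,W_{n'}$.

{\it Division.}
Let $\sN$ be a holomorphic injective matrix, with $\sN$, $\sN'$ and $(\sN^*\sN)^{-1}$
bounded by $e^{CT}$. For a smooth vector $\Xi$ put $\Omega=(\sN^*\sN)^{-1}\sN^*\Xi$.
Applying $\bar\partial$ to $\sN^*(\Xi-\sN\Omega)=0$, we get
\[
\sN^*\sN\,\bar\partial\Omega=(\sN')^*(\Xi-\sN\Omega)+\sN^*\bar\partial\Xi .
\]
So if $\bar\partial\Xi$ and the distance from $\Xi$ to the range of $\sN$ are small, then
$\bar\partial\Omega$ is small. Subtracting its Cauchy transform, we see that $\Omega$ is
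moderate on $\overline\triangle$ whenever it is moderate on $\partial\triangle$.

{\it The determinant.}
On the space of pairs $(v,\lambda)$ consider the $q$ linear forms
\[
\mathsf L_i(v,\lambda)=dQ_i(v)-\lambda_iQ_i ,
\]
evaluated at $F$. At a nonzero point of the cone over $X_I$ they are independent, because
the crossings are normal. By (b) and (c), $F/|F|$ is near this cone. By homogeneity, the
least singular value of $\mathsf L$ is at least $c\min(1,|F|)^d$. Its kernel has
dimension $n'+1$. The line $\bigwedge^{n'+1}\ker\mathsf L$ is spanned by the contraction
$\sN$ of the standard top multivector with $\mathsf L_1,\dots,\mathsf L_q$. This is a
polynomial in $F$, and $|\sN|\geq c\min(1,|F|)^{dq}$.

For $W=(v,a)$ put $\widetilde W=(v,\sum_\alpha\alpha\,a_\alpha/A_\alpha)$, and let
\[
\Xi=\prod_\alpha\frac{A_\alpha}{\omega_\alpha}\cdot
\widetilde W_0\wedge\dots\wedge\widetilde W_{n'} .
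\]
Each vector $\alpha$ occurs at most once in a nonzero term of the expansion. So $\Xi$ is
holomorphic and moderate, and it stays so if one factor $\widetilde W_k$ is omitted. If
$\lambda$ is the second component of $\widetilde W$, then
$\mathsf L_i(\widetilde W)=d\cR_i(W)-\lambda_i\cR_i$. Hence the contraction of $\Xi$ with
$\mathsf L_i$ is a sum of moderate multiples of the $d\cR_i(W_k)$, minus $\cR_i$ times
the contraction of $\Xi$ with $\lambda_i$. It is therefore small. So the distance from
$\Xi$ to $\C\sN$ is small. By (c) and the division argument, the quotient $\Omega$ is
moderate on $\overline\triangle$. This holds for any choice of tangent vectors $W_k$.

Now compare the components in $\bigwedge^{n'+1}\C^{n+1}$ at $z_0$. That of $\sN$ has norm
$|\bigwedge_{i\in I}dQ_i|\prod_{i\notin I}|Q_i|\leq C|F|^{d-\#I}$. That of $\Xi$ has norm
at least $c\,|F\wedge F'|\,|F|^{2n'-2}\prod|A_\alpha/\omega_\alpha|$. By (d),
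\begin{equation}\label{lower}
|\Omega(z_0)|\geq\exp\big((d-\kappa-n-n'-C\eps)T\big).
\end{equation}
For small $\eps$ this is a contradiction, except in case (C1) with $d=2n-1$.

{\it The case $d=2n-1$.}
Here $n'=n-1\geq2$ and $|\Omega(z_0)|\geq e^{-C\eps T}$. Write $\Omega[W]$ for the
function given by the same formula with $W$ in place of $W_{n'}$. It is pointwise linear
in $W$. Since $\Omega[Y]$ is moderate and $|F_0(z_0)|\leq e^{-(1-\eps)T}$, formula
(\ref{W}) shows that $|\Omega[W_{0m}(G^m)](z_0)|\geq e^{-C\eps T}$ for some $m$.

Put $\eta_l=\Omega[U(x_lG^m)]$, so that $|\eta|\leq e^{CT}$. The entries of the bivector
$F\wedge\eta$ are the functions $\Omega[W_{ll'}(G^m)]$. So it is moderate, its
$\bar\partial$ is small, and its norm at $z_0$ is at least $e^{-C\eps T}$. For a covector
$y$, consider the form
\[
\Xi_1(y)=Q_1\big(y(F)\eta-y(\eta)F\big).
\]
Its coefficients are polynomials of degree $d$ in $F\wedge\eta$. Since $X$ contains no
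line, compactness gives $|\Xi_1|\geq c|F\wedge\eta|^d$. Up to the small term
$Q_1(F)(-y(\eta))^d$, the form $\Xi_1$ is divisible by $y(F)$. Apply the division
argument with $\sN$ the multiplication by $y(F)$, all of whose singular values are
comparable to $|F|$. It shows that $|\Xi_1|/|F|$ is moderate. But at $z_0$ this quotient
is at least $e^{(1-C\eps)T}$, a contradiction.
\end{proof}

We fix such an $\eps<1/10$ for the rest of the section.

\begin{lemma}\label{good}
For $b\in E_I$ there is $T_0$ with the following property. If $f$ is an admissible entire
curve in $X_I$ and $T_f(z,R)\geq T_0$, then at some point of $D(z,2R)$
\[
Rf^{\#}\geq1,\qquad\prod_{i\notin I}|Q_i(F)|\geq|F|^{d'}/T_0 .
\]
\end{lemma}
\begin{proof}
Otherwise take counterexamples with $T_0\to\infty$, rescaled so that $z=0$ and $R=1$.
They do not form a normal family in $D(2)$. The Brody--Zalcman lemma gives a nonconstant
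admissible entire curve $g$ in $X_I$. As $b\in E_I$, it lies in no other $X_i$. So there
is a point at which $g^{\#}\neq0$ and $g\notin\bigcup_{i\notin I}X_i$. The corresponding
points of the approximating curves eventually satisfy both inequalities.
\end{proof}

\begin{lemma}\label{tower}
Let $\mu$ be a finite measure on $\C$ with $\mu(\overline\triangle)\geq1$. Suppose that,
for some $C,\lambda>0$,
\begin{equation}\label{rev}
\mu(D(z,tR))\leq Ct^\lambda\mu(\overline D(z,R))\qquad(|z|\leq10,\ 0<t,R\leq1).
\end{equation}
Given $\theta\in(0,1)$, there is $c_0>0$ such that the following holds for all large
$j_0$. If $\eta_j\in(0,1]$ $(j_0<j\leq J)$ satisfy $\eta_{j-1}=j^{-40}\eta_j$, then there
are families $\cB_j$ of disjoint discs in $D(4)$ which satisfy {\rm(\ref{nest})}, such
that
\[
\#\cB_j\geq1/(2\eta_j),\qquad\mu(\tfrac\theta4B)\geq c_0\eta_j\quad(B\in\cB_j).
\]
\end{lemma}
\begin{proof}
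Constants depend on $\mu$. We first show that, for $\eta\leq1$, at most $C/\eta$ dyadic
squares $Q\subset[-3,3)^2$ of side at most $1$ have $\mu(Q)>\eta$. The bound is trivial
for those of side at least $1/\log_2(2\mu(\C)/\eta)$.

For any other such $Q$, choose a dyadic square $Q^*$ of the same side which maximizes
$2^{-k}\mu(Q^*)$, where $k$ is the distance between the centres divided by the side. Then
$\mu(Q^*)\geq2^k\eta$, so $Q^*\subset D(10)$. Also $\mu(3Q^*)\leq C\mu(Q^*)$. A given
$Q^*$ arises from at most $C(\mu(Q^*)/\eta)^{1/2}$ squares. By (\ref{rev}), among the
squares $Q^*$ containing a given point, the $i$-th smallest has mass at least
$c2^{\lambda i}\eta$. So the number to be estimated is at most
\[
C\int\sum_{Q^*\ni x}(\eta\,\mu(Q^*))^{-1/2}\,d\mu(x)\leq C/\eta .
\]

Partition $[-2,2)^2$ into the maximal dyadic squares $Q$ of side at most $1$ with
$\mu(3Q)\leq\eta_j$. By the count above, there are at most $C/\eta_j$ of them. Let
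$\delta_j(x)$ be the side of the one containing $x$. By maximality, $\delta_j(x)$ and
$\delta_j(x')$ differ by a factor at most $16$ whenever $D(x,\delta_j(x)/10)$ meets
$D(x',\delta_j(x')/10)$.

Choose a disc $B_j(x)$ with centre $x$ and radius in $[\delta_j(x)/20,\delta_j(x)/10]$
whose {\it collar} $(1+2j^{-2})B_j(x)\setminus(1-2j^{-2})B_j(x)$ has mass at most
$Cj^{-2}\eta_j$. Note that $\mu(5B_j(x))\leq\eta_j$. Subdividing each square into
$O(\theta^{-2})$ parts, we see that for small $c_0$ the points with
$\mu(\frac\theta4B_j(x))<c_0\eta_j$ lie in a set of mass at most $1/4$. The points with
$\delta_{j-1}(x)>j^{-12}\delta_j(x)$ have mass at most
$C\eta_j^{-1}j^{24}\eta_{j-1}=Cj^{-16}$.

We construct $\cB_j$, with exactly $\lceil1/(2\eta_j)\rceil$ members, by descending
induction. Discard the first of these two sets for the index $j$, the second one for all
indices, and the collars of all discs already chosen. If $j_0$ is large, mass at least
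$1/2$ remains. By Vitali's lemma, the remaining set is covered by the $5$-fold dilates of
disjoint discs $B_j(x)$ centred in it. There are at least $1/(2\eta_j)$ of these, and we
keep the required number.

If $B_i(x')$ meets $B_j(x)$ and $i<j$, then
$\delta_i(x')\leq j^{-12}\delta_j(x')\leq16j^{-12}\delta_j(x)$, and $x'$ is not in the
collar of $B_j(x)$. This gives (\ref{nest}).
\end{proof}

\noindent{\bf Proof of Theorem \ref{Picard}.}
For each $b\in E_I$ choose an admissible entire curve $f=f_b$ in $X_I$ with
$f^{\#}\leq f^{\#}(0)=1$. We divide $E_I$ into two parts, according to whether the ratio
\begin{equation}\label{ratio}
T_f(z,R)\big/\big(\mu_f(D(z,R))+1\big)
\end{equation}
is unbounded or bounded. We show that both parts have measure zero.

\medskip
\noindent{\bf Case 1: the ratio is unbounded.}
Fix a large number $K$. Take a sequence of discs $D$ along which (\ref{ratio}) tends to
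infinity. In each, choose $z_1$ maximizing $T_f(z,\dist(z,\partial D))$, and let $T$ be
the integer part of the maximum. Then $T\to\infty$ and $\mu_f(D)=o(T)$. Rescale
$D(z_1,\dist(z_1,\partial D))$ to $D(8K)$, and choose there the reduced representation
with
\[
\log|F(z)|=\int_{D(8K)}\log|z-\zeta|\,d\mu_f(\zeta).
\]
Then $\log|F|\leq o(T)$ and $\log|F(0)|=-T+o(T)$. By maximality, $\log|F|\geq-T-1$ on
$D(4K)$.

Define $R_0$ by $T_f(0,R_0)=T_0$. Then $R_0\to0$, and
$\log|F|\leq\log|F(0)|+T_0+o(T)$ on $D(2R_0)$. Move the origin to the point of this disc
given by Lemma \ref{good}. Now
\begin{gather*}
|F(0)|=e^{-T+o(T)},\qquad|F\wedge F'|(0)\geq e^{-2T-o(T)},\\
|Q_i(F(0))|\geq e^{-d_iT-o(T)}\quad(i\notin I).
\end{gather*}
The mean of $\log|F|$ on $|z|=1/2$ is at least $-o(T)$. So some Taylor coefficient of
some $F_l$, of index $o(T)$, is at least $e^{-o(T)}$.

Apply (\ref{fact}) in $D(2K)$. By the maximum principle,
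$\prod|A^0_\alpha(0)|\geq e^{-\kappa T-o(T)}$. Also $|G_i|\leq e^{o(T)}$. Let $s_i$ be the
integer part of $-\log|G_i(0)|$, so that $|s_i|\leq2dT$. By Harnack's inequality,
$e^{s_i}|G_i|\leq e^{CT/K}$ on $D(2)$. Put $A_{e_i}=G_iA^0_{e_i}$ and
$\omega_{e_i}=e^{-s_i}$. For the other $\alpha$ put $A_\alpha=A^0_\alpha$ and
$\omega_\alpha=1$. Skoda's theorem gives $\sum F_lC_l=1$ with $|C_l|\leq e^{3T+o(T)}$ on
$D(K)$.

Replace $F$, $A_\alpha/\omega_\alpha$ and $C_l$ by their Taylor polynomials of degree
$C_\eps T/\log K$. For a suitable $C_\eps$, the errors on $D(2)$ are below
$e^{-4T/\eps}$. Put $\eps'=\eps/10$. We apply Lemma \ref{few} with $H=T$ and $\eps'$. The
vector $x$ consists of the coefficients, in the basis $(z/2)^k$, of
\[
e^{-\eps'T}\big(F,\ A_\alpha/\omega_\alpha,\ e^{-3T}C_l\big),
\]
together with four numbers $e^{-\eps'T}t_k$. The mapping $P$ consists of
\[
e^{2T/\eps}\cR,\qquad e^{T}\Big(\sum F_lC_l-1\Big),\qquad e^{(1-\eps')T}F(0),\qquad
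e^T(t_kh_k-1),
\]
the first two being taken in $L^2(\partial D(2))$. Here $h_1$ is one entry of
$e^{2T}(F\wedge F')(0)$, $h_2=e^{d'T}\prod_{i\notin I}Q_i(F(0))$,
$h_3=e^{\kappa T}\prod A_\alpha(0)/\omega_\alpha$, and $h_4$ is one Taylor coefficient of
one $F_l$.

The number of choices of the $s_i$, $h_1$ and $h_4$ is polynomial in $T$. For one of
them, if $K$ is large, our curve gives a point with $|x|,|P|\leq1$. The coefficients of
$P$ are at most $e^{C_1T}$, with $C_1$ independent of $K$. So for large $K$ the number of
unknowns is as small as Lemma \ref{few} requires.

To check the remaining hypothesis, take any point with $|x|,|P|\leq e^{\eps'T}$ and a lift
as in Lemma \ref{few}. Then $|h_k|\geq e^{-3\eps'T}$, and the B\'ezout identity gives
$|F|\geq e^{-4T}$ on $\triangle$. A polynomial of degree $N$ is at least $e^{-CN}$ times
its largest coefficient on some circle $|z|=R$ with $1/2\leq R\leq1$; to see this, factor
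it and average $\log|R-|\zeta||$ over $R$ for each root $\zeta$. So the bound on $h_4$
gives such a circle on which $|F|\geq e^{-\eps T}$. On the disc which it bounds, (a)--(d)
of Lemma \ref{obstruction} hold, which is impossible.

Thus every $b$ of Case 1 lies in infinitely many members of a fixed sequence of sets,
indexed by the integers $T$, of measure at most $T^{C}e^{-\eps'T}$. By the Borel--Cantelli
lemma, these $b$ form a null set.

\medskip
\noindent{\bf Case 2: the ratio is bounded.}
Suppose that these $b$ have positive outer measure. Then there is a set $E$ of positive
outer measure on which (\ref{ratio}) is at most $C_0$, with $C_0$ and $T_0$ independent of
$b$. For $b\in E$ the total mass of $\mu_f$ is infinite. The function
$(T_f(z,R)-C_0)R^{-1/C_0}$ is nondecreasing in $R$, so
\begin{equation}\label{holder}
T_f(z,tR)\leq C_0+t^{1/C_0}T_f(z,R)\qquad(0<t\leq1).
\end{equation}

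{\it A common limit.}
Given $H$, choose a disc of $\mu_f$-mass $H$ whose radius is less than twice the infimum
of such radii. The infimum is positive because $f^{\#}\leq1$. Rescale this disc to
$\triangle$. Then every disc of radius $1/2$ has mass at most $H$. Choose $F$ on $D(100)$
so that $\log|F|$ is the logarithmic potential of $\mu_f|_{D(100)}$.

For $|z|\leq50$, truncating the logarithmic kernel at distance $t\leq1$ changes this
potential by $T_f(z,t)$. So by (\ref{holder}), the functions $H^{-1}\log|F|$ approach a
compact subset of $C(\overline D(50))$, uniformly in $b$.

Apply (\ref{fact}) in $D(90)$ and absorb the $G_i$. This gives functions $A_\alpha$ with
$\cR(F,A)=0$ and $|A_\alpha|\leq e^{CH}$. By Lemma \ref{good}, $|A_\alpha|\geq e^{-CH}$ at
some point of $D(4)$. So the subharmonic functions $H^{-1}\log|A_\alpha|$ lie in a compact
subset of $L^1(D(50))$.

By finite coverings and a diagonal argument, there are a sequence $H\to\infty$ and sets
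$E_H\subset E$, of outer measure at least $1/H$, such that uniformly for $b\in E_H$
\[
H^{-1}\log|F|\to u\ \text{ in }C(\overline D(50)),\qquad
H^{-1}\log|A_\alpha|\to v_\alpha\ \text{ in }L^1(D(50)).
\]
The limits are subharmonic, and $\sum_\alpha\alpha_iv_\alpha\leq d_iu$. Let $\mu$ be the
Riesz measure of $u$ on $D(40)$. Then $\mu(\overline\triangle)\geq1$. Passing to the limit
in (\ref{holder}) and in the bound for (\ref{ratio}), we see that $\mu$ satisfies
(\ref{rev}).

Let $F^*$ be the function $F$ of one fixed member of $E_H$. By Skoda's theorem and the
continuity of $u$, for each $b\in E_H$ there are functions $C_{lm}$ on $D(40)$ with
\begin{equation}\label{bez}
\sum_lF_lC_{lm}=(F_m^*)^3,\qquad|C_{lm}|\leq e^{2Hu+o(H)} .
\end{equation}
Let $\varphi_1,\dots,\varphi_r$ be the list of all the functions $F_l,A_\alpha,C_{lm}$.

{\it The tower.}
Let $\gamma$ be a sufficiently small multiple of $\eps^2$, depending only on $n$, the
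$d_i$ and $M$. Take $\theta$ from section 3, and $j_0$ large enough both for section 3 and
for Lemma \ref{tower}. Apply that lemma to $\mu$, and put
\[
T_j=c_0\eta_j/2,\qquad S_j=4T_j/\eps .
\]
If $\eta_J$ is small enough, this defines a tower, and in particular $\rho$. We have
$S_j\#\cB_j\geq c_0/\eps$, and $\sum1/(j\log j)$ diverges. So the size exceeds any given
bound when $J$ is large. We make it exceed $10^4\mathfrak n/\gamma$, where $\mathfrak n$ is
the constant found below, which does not depend on the tower.

For $B\in\cB_j$, the Green potential of $\mu$ in $\frac\theta2B$ exceeds $T_j$ at the
centre. As $u$ is continuous, there is a concentric disc $K_B\subset\frac\theta2B$ whose
Green potential has maximum exactly $T_j$. By the maximum principle, it is attained at a
point $z_B^*$ of the support of $\mu$.

{\it The system.}
Let $\rho'$ be a sufficiently small multiple of $\rho$. Convolve $u$ and the $v_\alpha$ with
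one radial mollifier. We obtain smooth subharmonic functions $\tilde u,\tilde v_\alpha$ with
\[
u\leq\tilde u\leq u+\rho',\qquad\sum_\alpha\alpha_i\tilde v_\alpha\leq d_i\tilde u .
\]
Let $u_k$ be $\tilde u$, $\tilde v_\alpha$ or $2\tilde u$, according as $\varphi_k$ is
$F_l$, $A_\alpha$ or $C_{lm}$. Then $|\varphi_k|\leq e^{Hu_k+o(H)}$ on $D(30)$.

Fix a smooth subharmonic function $u_0\geq0$ which vanishes on $D(5)$ and is at least $3$
outside $D(9)$. Apply Lemma \ref{atom} to the Riesz measure of $u_k+u_0$ on $D(20)$, and
multiply the resulting polynomial by an exponential. We obtain a holomorphic function $p_k$
on $D(15)$, with simple zeros, such that
\[
|p_k(z)|=e^{H(u_k+u_0)(z)+o(H)}\dist(z,p_k^{-1}(0)).
\]
Let $Z_k$ be the set of its zeros inside a circle of radius about $10$ which stays at
distance $H^{-2}$ from all of them. Then $\sum\#Z_k\leq\mathfrak nH$, where $\mathfrak n$
depends only on $r$ and on the masses of $u,v_\alpha,u_0$ in $D(30)$. By Cauchy's formula on
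this circle,
\begin{equation}\label{plain}
\varphi_k/p_k=\psi_k+O(e^{-2H})\quad\text{on }D(5),
\end{equation}
where $\psi$ is a plain field with $\|\psi\|\leq e^{o(H)}$.

Change the radius of $K_B$ by $o(1)$ so that $\Gamma_B=\partial K_B$ stays at distance
$H^{-2}$ from the nodes. For an arbitrary field $\psi$, let $F,A,C$ now stand for the
functions $p_k\psi_k$. Define
\begin{align*}
P_z&=\Big(e^{-Hd_i\tilde u}\cR_i(F,A),\ \
e^{-3H\tilde u}\Big(\sum_lF_lC_{lm}-(F_m^*)^3\Big)\Big)(z),\\
h_B&=\Big(e^{-H((2+d')\tilde u+\sum\tilde v_\alpha)}\,(F_lF_m'-F_mF_l')
\prod_{i\notin I}Q_i(F)\prod_\alpha A_\alpha\Big)(z_B).
\end{align*}
The degrees are bounded in terms of $n$, the $d_i$ and $M$, and the coefficients are
$e^{o(H)}$. It remains to choose the point $z_B$ and the pair $(l,m)$ in $h_B$. We call these
choices, for all $B$, a {\it marking}.

{\it Solvability.}
Let $\hat u,\hat v_\alpha$ be the harmonic functions in $K_B$ with boundary values
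$\tilde u,\tilde v_\alpha$. Fix $\delta$ so small that $D(z_B^*,4\delta)\subset K_B$ and that
$u$ and the Green potential oscillate by at most $\rho'$ on this disc.

Let $b\in E_H$, and return to its curve $f$. Since $T_f(z_B^*,\delta)\to\infty$, Lemma
\ref{good} applies. The subharmonic function
\[
H^{-1}\log\Big(|F\wedge F'|\prod_{i\notin I}|Q_i(F)|\Big)
\]
is at most $(2+d')u+o(1)$, and attains this bound up to $o(1)$ at a point of
$D(z_B^*,2\delta)$. By the sub-mean inequality, it is at least $(2+d')u-C\rho'$ on half of the
disc of radius $\delta$ about that point.

At a point $z$ of this half, $|F\wedge F'|$ and the $|Q_i(F)|$ are within a factor
$e^{C\rho'H}$ of $e^{2H\tilde u}$ and $e^{d_iH\tilde u}$. Since $\cR=0$ and
$\sum\alpha_i\tilde v_\alpha\leq d_i\tilde u$, each $|A_\alpha|$ is within such a factor of
$e^{H\tilde v_\alpha}$. So $|h_B|\geq e^{-\rho H}$ for $z_B=z$ and a suitable pair $(l,m)$.

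The function $H^{-1}(V-\sum\log|A_\alpha|)$ is subharmonic by (\ref{fact}). It is at most its
mollification, hence at most $\kappa\tilde u-\sum\tilde v_\alpha+o(1)$. By the maximum
principle it is at most $\kappa\hat u-\sum\hat v_\alpha+o(1)$ in $K_B$. Evaluating at $z$, we
find that
\begin{equation}\label{mark}
|\hat u-\tilde u-T_j|\leq\rho,\qquad
\sum_\alpha(\hat v_\alpha-\tilde v_\alpha)\leq\kappa T_j+\rho\qquad\text{at }z_B=z .
\end{equation}

Call a marking {\it allowed} if each $z_B$ lies in $D(z_B^*,3\delta)$, satisfies (\ref{mark}),
and is at distance $\geq H^{-2}$ from the nodes. By (\ref{bez}) and (\ref{plain}), for every
$b\in E_H$ the system is solvable at $b$ for a set of allowed markings of measure at least
$c>0$. Solvability is a closed condition in $b$ and the marking. So by Fubini's theorem there is
one allowed marking for which the system is solvable on a subset of $\cK$ of measure at least
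$c/H$.

{\it Rigidity.}
Suppose that (\ref{rigid}) holds for some $B\in\cB_j$. Put $T=T_jH$ and
$\Delta_0=\gamma S_jH=4\gamma T/\eps$; note that $\rho H\leq\Delta_0$. The functions
$p_k\psi_k$ and $p_k\dot\psi_k$ are holomorphic in $\theta B$. On $K_B$ they and their
derivatives are at most $e^{Hu_k+2\Delta_0}$.

Choose holomorphic functions $\omega,\omega_\alpha$ in $K_B$ with $|\omega|=e^{H\hat u}$ and
$|\omega_\alpha|=e^{H\hat v_\alpha}$. Their logarithmic derivatives are $O(H)$. Divide $F$ by
$\omega$, and divide $A_{e_i}$ and $\omega_{e_i}$ by $\omega^{d_i}$. Do the same with the
variations. This divides $\cR_i$ by $\omega^{d_i}$. We check the conditions of Lemma
\ref{obstruction} on the disc $(1-1/H)K_B$, rescaled to $\triangle$.

The quantities in (a) are at most $e^{3\Delta_0}$. The residuals and their variations are
holomorphic, and have $L^2$ norm at most $e^{-S_jH/2}=e^{-2T/\eps}$ on $\Gamma_B$. So (b) follows
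from Cauchy's formula.

In the same way, the error in the identity (\ref{bez}) is at most $|\omega|^3e^{-T/\eps}$, while
$|F^*|\geq|\omega|e^{-2T}$. Hence, before the division by $\omega$,
\[
|F|\geq c\,|F^*|^3e^{-2H\tilde u-2\Delta_0}\geq e^{H\tilde u-C\Delta_0}.
\]
This gives (c), because $\hat u-\tilde u$ is at most $T_j+\rho$ in $K_B$ and is $O(1/H)$ on the
boundary of the smaller disc.

Finally, $|h_B|\geq\frac12e^{-\Delta_0}$. Each factor of $h_B$, normalized by its own weight, is at
most $e^{C\Delta_0}$. So each is at least $e^{-C\Delta_0}$. Together with (\ref{mark}), this gives
(d) at $z_B$.

By the choice of $\gamma$, all the losses $C\Delta_0$ are below $\eps T$. This contradicts Lemma
\ref{obstruction}, so the system is rigid. By Theorem \ref{Sard}, it is solvable only on a set of
measure at most $e^{-cH}$. This contradicts the lower bound $c/H$, and completes the
proof.\hfill$\square$

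\section{Hyperbolicity and the theorems of Montel and Lappan}
We keep the notation $X=X_1\cup\dots\cup X_q$ and $d=\sum d_i$. By {\it almost every} $X$ we mean
that the equations lie outside a closed set of measure zero in $\cP$. In particular, each conclusion
holds on a dense open set.

\begin{theorem}\label{Kob}
Let $n\geq3$ and $d\geq2n-1$. Almost every hypersurface of degree $d$ in $P^n(\C)$ is Kobayashi
hyperbolic.
\end{theorem}

\begin{theorem}\label{Montel}
Let $n\geq1$, and let $m_i\in\{1,2,\dots,\infty\}$ satisfy $\sum d_i(1-1/m_i)>2n$. For almost every
$X$, the holomorphic mappings of a domain in $\C^m$ into $P^n(\C)$ which meet each $X_i$ only with
multiplicity at least $m_i$ form a normal family.

In particular, if $d\geq2n+1$, then for almost every $X$ the mappings omitting $X$ form a normal
family, and $P^n(\C)\setminus X$ is hyperbolically embedded in $P^n(\C)$. If $d\leq2n$, this fails on
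a nonempty Zariski open subset of $\cP$.
\end{theorem}

\begin{theorem}\label{Lappan}
Let $n\geq1$ and $d\geq2n+3$. For almost every $X$, every holomorphic mapping
$f:\triangle\to P^n(\C)$ with
\begin{equation}\label{Lap}
\sup\{(1-|z|^2)f^{\#}(z):\ z\in f^{-1}(X)\}<\infty
\end{equation}
is normal. If $d\leq2n+2$, this fails on a nonempty Zariski open subset of $\cP$.
\end{theorem}

With $d_i=1$ and $m_i=2$, Theorem \ref{Picard} also shows that for almost every choice of $4n+1$
hyperplanes, no nonconstant entire curve is totally ramified over all of them. So the example of
\cite{T} recalled in the introduction is exceptional.

For the sharpness statements we need lines with few intersections. For one hypersurface of degree $2n$
they were found by Zaidenberg \cite{Z}.

\begin{lemma}\label{line}
For $b$ in a nonempty Zariski open subset of $\cP$, some line meets $X$ in at most
$2+\max(d-2n,0)$ points.
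\end{lemma}
\begin{proof}
By adding hyperplanes we may assume that $d\geq2n$. First let the $Q_i$ be products of $d$ linear forms
in general position. Let $p$ be the common zero of $n$ of these forms, and $p'$ that of $n$ others. The
line $pp'$ is not contained in $X$. Let $a_i,a_i'$ be the orders of $Q_i$ on this line at $p,p'$, so
that $\sum a_i=\sum a_i'=n$.

Require these orders of vanishing at a nearby pair of points, on the line joining them. This is a system
of $2n$ holomorphic equations in $2n$ unknowns. It forces each point to lie on its $n$ hyperplanes, so
$(p,p')$ is an isolated solution. Hence the system has a nearby solution for all nearby $b$. The set of
$b$ in the lemma is constructible and has an interior point, so it contains a nonempty Zariski open set.
\end{proof}

\noindent{\bf Proof of Theorem \ref{Kob}.}
By case (C1) of Theorem \ref{Picard}, almost every $X$ contains no nonconstant entire curve. Such an $X$
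is hyperbolic by Brody's theorem \cite{Br}.\hfill$\square$\\

\noindent{\bf Proof of Theorem \ref{Montel}.}
If the family is not normal, the Brody--Zalcman lemma gives a nonconstant entire curve. Multiplicities do
not decrease on restriction to a line, so this curve is admissible in the sense (C2). Theorem \ref{Picard}
excludes this for almost every $X$. When all $m_i=\infty$, normality of the discs omitting $X$ is
equivalent to hyperbolic embeddedness \cite{Ki}.

If $d\leq2n$, Lemma \ref{line} gives a copy of $\C^*$ in the complement of $X$. The mappings $e^{kz}$,
$k\geq1$, into it do not form a normal family.\hfill$\square$\\

\noindent{\bf Proof of Theorem \ref{Lappan}.}
Suppose that $f$ satisfies (\ref{Lap}) and is not normal. Its compositions with the automorphisms of
$\triangle$ satisfy (\ref{Lap}) with the same bound. The Brody--Zalcman lemma gives such compositions
$f_k$, points $z_k\to z_0\in\triangle$ and numbers $u_k\to0$, for which
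$g_k(\zeta)=f_k(z_k+u_k\zeta)$ tends to a nonconstant entire curve $g$.

Let $g(\zeta_0)\in X_i$ and $g(\C)\not\subset X_i$. By Hurwitz's theorem there are $\zeta_k\to\zeta_0$
with $g_k(\zeta_k)\in X_i$. Then $g_k^{\#}(\zeta_k)=O(|u_k|)$, so $g^{\#}(\zeta_0)=0$. Thus $g$ is
admissible in the sense (C3). Theorem \ref{Picard} excludes this for almost every $X$.

If $d\leq2n+2$, take a line meeting $X$ in at most four points, by Lemma \ref{line}. Let $\wp$ be an
elliptic function of order two with values in this line, whose branch values include these points. Put
$f(z)=\wp(w)$ with $w=1/(1-z)$. Then $f^{\#}=0$ on $f^{-1}(X)$. But
\[
(1-|z|^2)f^{\#}(z)=(2\operatorname{Re}w-1)\,\wp^{\#}(w)
\]
is unbounded, by periodicity. So $f$ is not normal.\hfill$\square$

\end{document}
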